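\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\rN}{\mathrm{N}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Weyl's law on Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the eigenvalue counting function of the Dirichlet or Neumann Laplacian on any generalized Sierpi\'nski carpet equals a power times a log-periodic function, up to an error of smaller power order. This extends the theorem of Kigami and Lapidus from finitely ramified fractals to carpets, where such asymptotics were known only after averaging in the spectral parameter. We also prove a local version, determine the jumps of the periodic function, and construct carpets for which it is not constant.
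\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns a problem in analysis on fractals. In 1993, following work of Fukushima and Shima on the gasket \cite{FS}, Kigami and Lapidus \cite{KL} proved the analogue of Weyl's law for post-critically finite self-similar sets. The boundary of such a set is finite, so the Dirichlet and Neumann counting functions differ by a bounded amount, and their proof depends on this. For the Sierpi\'nski carpet, the basic example of an infinitely ramified fractal, the corresponding law has to our knowledge remained open. We prove it here for all generalized Sierpi\'nski carpets.

We begin with the setting. Fix integers $d\geq2$ and $\ell\geq3$ and a set $S\subsetneq\{0,\dots,\ell-1\}^d$ with $m$ elements. Put $\Psi_a(x)=(x+a)/\ell$ and $F_1=\bigcup_{a\in S}\Psi_a([0,1]^d)$. The nonempty compact set $F=\bigcup_{a\in S}\Psi_a(F)$ is a \emph{generalized Sierpi\'nski carpet} \cite{BB99,BBKT} if
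\begin{itemize}
\item $F_1$ is invariant under the isometries of $[0,1]^d$, has connected interior, and contains $[0,1]\times\{0\}^{d-1}$;
\item whenever $n\geq 1$ and $B$ is a cube of side $2\ell^{-n}$ with vertices in $\ell^{-n}\Z^d$, the interior of $B\cap F_1$ is empty or connected.
\end{itemize}
Examples are the standard carpet ($d=2$, $\ell=3$, $m=8$) and the Menger sponge ($d=3$, $\ell=3$, $m=20$). We write $\partial F=F\setminus(0,1)^d$. The normalized Hausdorff measure $\mu$ on $F$ satisfies $\int u\,d\mu=m^{-1}\sum_a\int u\circ\Psi_a\,d\mu$ and $\mu(\partial F)=0$. All functions are real-valued, and $\|\cdot\|$ is the norm of $L^2(F,\mu)$.

The Laplacian on $F$ was constructed by Barlow and Bass \cite{BB89,BB99} and by Kusuoka and Zhou \cite{KZ}, and it is unique up to a constant factor \cite{BBKT}. It is given by a regular Dirichlet form $(\cE,\cF)$ in $L^2(F,\mu)$ with $1\in\cF$ and $\cE[1]=0$. With $\cC=\cF\cap C(F)$, the known facts that we need are the following.
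\begin{enumerate}
\item[(E1)] If $u\in\cC$ and $g$ is an isometry of $[0,1]^d$, then $u\circ g\in\cC$ and $\cE[u\circ g]=\cE[u]$.
\item[(E2)] A function $u\in C(F)$ lies in $\cC$ if and only if $u\circ\Psi_a\in\cC$ for all $a\in S$. In this case $\cE[u]=\rho\sum_{a\in S}\cE[u\circ\Psi_a]$, where $\rho>0$ is a constant with $\tau:=\rho m>1$.
\item[(E3)] The form has a continuous, strictly positive heat kernel, and $p_t(x,y)\leq Ct^{-\ln m/\ln\tau}$ for $0<t\leq1$.
\end{enumerate}
For (E1) and (E2) in this formulation see \cite[Section 2]{Ka23}, and for (E3) see \cite{BB99,BBKT}.

The Neumann Laplacian $H^\rN$ is the nonnegative operator associated with $(\cE,\cF)$. The Dirichlet Laplacian $H^\rD$ is obtained by restricting $\cE$ to the closure of $\cC_0=\{u\in\cC: u|_{\partial F}=0\}$. For $\#\in\{\rD,\rN\}$ the spectrum of $H^\#$ is discrete by (E3). We list it as $\lambda_1^\#\leq\lambda_2^\#\leq\dots$, with multiplicities, and note that $0=\lambda_1^\rN<\lambda_2^\rN$. Let $N^\#(\lambda)$ be the number of eigenvalues strictly below $\lambda$, and set
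$$
\alpha=\frac{\ln m}{\ln\tau}\,,\qquad \beta=\frac{\ln(m-1)}{\ln\tau}<\alpha\,.
$$
The number $2\alpha$ is the spectral dimension of $F$. Our main result is as follows.

\begin{theorem}\label{main}
Let $F$ be a generalized Sierpi\'nski carpet. There is a left-continuous function $G$ on $\R$ with period $\ln\tau$ and $0<\inf G\leq\sup G<\infty$ such that, for $\#\in\{\rD,\rN\}$,
\begin{equation}\label{eq:weyl}
N^\#(\lambda)=G(\ln\lambda)\,\lambda^\alpha+O(\lambda^\beta)\qquad\text{as }\lambda\to\infty\,.
\end{equation}
More precisely, for every integer $n\geq0$ and all $0<\lambda\leq\tau^n\lambda_2^\rN$,
\begin{equation}\label{eq:explicit}
N^\rD(\lambda)\leq G(\ln\lambda)\,\lambda^\alpha\leq N^\rN(\lambda)\leq N^\rD(\lambda)+2^d(m-1)^n\,.
\end{equation}
\end{theorem}

On the standard carpet, at energies of order $\tau^n$, the main term has order $8^n$ and the error is $O(7^n)$. By the variational principle, \eqref{eq:weyl} also holds for every operator that lies between $H^\rN$ and $H^\rD$ in the sense of forms.

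The closest earlier results are due to Hambly and Kajino. Hambly \cite{Ha} obtained log-periodic asymptotics for the heat trace and for the integrated counting function. Kajino \cite{Ka10,Ka14} extended the heat trace asymptotics to a large class of self-similar sets and found the lower order terms. For the counting function itself the order of growth $\lambda^\alpha$ was known. A Tauberian theorem cannot close the gap, because the limiting profile may have jumps. A positive fraction of the eigenvalues could form narrow clusters, with the Neumann clusters just below the points $\tau^nE$ and the Dirichlet clusters just above them. Averaged quantities would not detect this, while \eqref{eq:weyl} would fail even with the error $o(\lambda^\alpha)$. As far as we are aware, even the consequence $N^\rN(\lambda)/N^\rD(\lambda)\to1$ of Theorem~\ref{main} is new.

What our proof has in common with the work of Frank and Larson on Robin Laplacians \cite{FL} (see also \cite{FL2}) is the following strategy. Instead of studying two boundary conditions separately, one studies the difference of their spectral functions, in which the inaccessible terms cancel. One splits this difference, by means of a third boundary condition, into two pieces that have a sign by the variational principle. In \cite{FL} the pieces are integrated and inserted into a Tauberian theorem, which gives results for Riesz means of order at least one. To reach the counting function we use the splitting in the bracketing inequalities instead. We work on one of the $2^d$ orthants of $F$ and choose a mixed boundary condition there. By reflection symmetry, one of the two pieces is gained in Neumann bracketing and the other in Dirichlet bracketing. Hence, when $\lambda$ is multiplied by $\tau$, the difference grows at most by the factor $m-1$ rather than $m$.

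With Theorem~\ref{main} at hand, a Tauberian argument for monotone differences, as in \cite{FL}, works also at the jumps of $G$. It leads to a local Weyl law.

\begin{theorem}\label{density}
Let $(\varphi_n)$ be an orthonormal basis with $H^\#\varphi_n=\lambda_n^\#\varphi_n$, and let $V\in L^1(F,\mu)$. Then, as $\lambda\to\infty$,
$$
\sum_{\lambda_n^\#<\lambda}\int_F V\varphi_n^2\,d\mu=G(\ln\lambda)\,\lambda^\alpha\int_FV\,d\mu+o(\lambda^\alpha)\,.
$$
\end{theorem}

Our remaining results concern the function $G$. Put
$$
\nu(\lambda)=G(\ln\lambda)\,\lambda^\alpha\,,\qquad \cL(\lambda)=\ker(H^\rD-\lambda)\cap\ker(H^\rN-\lambda)\,.
$$
An element of $\cL(\lambda)$ can be shrunk into a cell of $F$ and extended by zero, which produces a localized eigenfunction. This turns out to be the only source of jumps.

\begin{corollary}\label{jumps}
The multiplicity of $\lambda\geq1$ as an eigenvalue of $H^\#$ is $\dim\cL(\lambda)+O(\lambda^\beta)$. For all $\lambda>0$,
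$$
\nu(\lambda+)-\nu(\lambda)=\lim_{n\to\infty}m^{-n}\dim\cL(\tau^n\lambda)\,.
$$
Moreover, $G$ is continuous if and only if $\cL(\lambda)=\{0\}$ for all $\lambda>0$.
\end{corollary}

Results of this kind are known for finitely ramified fractals \cite{BK,Ki} and for graphs \cite{LV}, where a change of boundary condition has finite rank.

Finally, the periodic factor cannot in general be replaced by a constant. In fact, carpets can have spectral gaps in the sense of \cite{St}.

\begin{theorem}\label{gaps}
For every $K>1$ there is a generalized Sierpi\'nski carpet in $\R^2$ such that
$$
\lambda^\#_{m^n+1}\geq K\lambda^\#_{m^n}\qquad\text{for all }n\geq0\text{ and }\#\in\{\rD,\rN\}\,,
$$
and such that $G$ is not constant.
\end{theorem}

We do not determine whether $G$ is continuous, or whether it is nonconstant, for the standard carpet; see \cite{BHS,BKS} for numerical studies. Nor do we claim that $\beta$ is optimal. On the standard carpet, the boundary term in Kajino's heat trace expansion corresponds to $3^n$ rather than $7^n$.

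\section{Asymptotics of the counting function}

This section contains the proof of Theorem~\ref{main}. For a quadratic form $q$ on a real vector space $W$, let $\ind(q;W)$ be the supremum of the dimensions of subspaces on which $q$ is negative definite. We use two elementary rules.
\begin{itemize}
\item If $A\colon W\to W'$ is linear and $q'[Au]=c\,q[u]$ for a fixed $c>0$, then $\ind(q;W)\leq\ind(q';W')$.
\item The index is additive under finite $q$-orthogonal direct sums.
\end{itemize}
Let $\cE_\lambda[u]=\cE[u]-\lambda\|u\|^2$. Since $\cC$ and $\cC_0$ are form cores,
$$
N^\rN(\lambda)=\ind(\cE_\lambda;\cC)\,,\qquad N^\rD(\lambda)=\ind(\cE_\lambda;\cC_0)\,.
$$
By (E2),
\begin{equation}\label{eq:scaling}
\cE_{\tau\lambda}[u]=\rho\sum_{a\in S}\cE_\lambda[u\circ\Psi_a]\qquad\text{for }u\in\cC\,.
\end{equation}
Restricting to the cells $\Psi_a(F)$, or gluing functions from $\cC_0$, gives the familiar bracketing inequalities
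\begin{equation}\label{eq:bracket}
mN^\rD(\lambda)\leq N^\rD(\tau\lambda)\leq N^\rN(\tau\lambda)\leq mN^\rN(\lambda)\,.
\end{equation}

\subsection{Folding}

We shall cut $F$ along the midplanes of its cells as well as along their faces. Folding maps are a standard tool on carpets \cite{BB99,BBKT}, and were applied to eigenfunctions in \cite{BHS}. We derive what we need from (E1) and (E2).

Let $T=F\cap[0,\frac12]^d$ and define
$$
\pi\colon\R^d\to[0,\tfrac12]^d\,,\qquad \pi(x)=\bigl(\dist(x_1,\Z),\dots,\dist(x_d,\Z)\bigr)\,.
$$
A \emph{half-cube} is a closed cube of side $\frac12$ of the grid $\frac12\Z^d$. The map $\pi$ sends each half-cube $Q$ isometrically onto $[0,\frac12]^d$, and we denote the inverse by $\iota_Q$. By the symmetry of $F$, for $a\in\Z^d$ the set $a+F$ is the union of the sets $\iota_Q(T)$ with $Q\subset a+[0,1]^d$. Set
$$
\cT=\{f\in C(T): f\circ\pi|_F\in\cC\}\,,\qquad q_\lambda[f]=2^{-d}\cE_\lambda[f\circ\pi|_F]\,.
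$$

\begin{lemma}\label{fold}
A function $u\in C(F)$ lies in $\cC$ if and only if $u\circ\iota_Q\in\cT$ for all half-cubes $Q\subset[0,1]^d$. In this case
$$
\cE_\lambda[u]=\sum_{Q\subset[0,1]^d}q_\lambda[u\circ\iota_Q]\,.
$$
\end{lemma}

\begin{proof}
Fix $i$ and let $s(x)=\operatorname{sgn}(x_i-\frac12)$. We first show that if $w\in\cC$ vanishes on $\{x_i=\frac12\}$, then
\begin{equation}\label{eq:sign}
sw\in\cC\qquad\text{and}\qquad\cE_\lambda[sw]=\cE_\lambda[w]\,.
\end{equation}
For $\delta>0$ let $w_\delta=\operatorname{sgn}(w)(|w|-\delta)_+$. By the Markov property, $w_\delta\in\cC$ and $\cE[w_\delta]\leq\cE[w]$. Since $w_\delta$ vanishes near $\{x_i=\frac12\}$, for large $n$ the continuous function $sw_\delta$ equals $w_\delta$ or $-w_\delta$ on each cell $\Psi_{a_1}\circ\dots\circ\Psi_{a_n}(F)$. Applying (E2) $n$ times gives $sw_\delta\in\cC$ and $\cE[sw_\delta]=\cE[w_\delta]$. As $\delta\to0$, we have $sw_\delta\to sw$ uniformly. Closed forms are lower semicontinuous, so $sw\in\cC$ and $\cE[sw]\leq\cE[w]$. The same argument applied to $sw$ gives the reverse inequality. Since $|sw|=|w|$, this proves \eqref{eq:sign}.

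Now write $u\in C(F)$ as $v+w$, with $v$ even and $w$ odd under $x_i\mapsto1-x_i$. The even extensions of the restrictions of $u$ to the two halves of $F$ are $u^\pm=v\pm sw$. By (E1) and \eqref{eq:sign},
$$
u\in\cC\iff v,w\in\cC\iff v,sw\in\cC\iff u^+,u^-\in\cC\,.
$$
In this case $v$ and $w$ are $\cE_\lambda$-orthogonal by (E1), so
$$
\cE_\lambda[u]=\cE_\lambda[v]+\cE_\lambda[sw]=\tfrac12\bigl(\cE_\lambda[u^+]+\cE_\lambda[u^-]\bigr)\,.
$$
Performing this step for $i=1,\dots,d$ in turn replaces $u$ by the $2^d$ functions $u\circ\iota_Q\circ\pi$, and the lemma follows.
\end{proof}

Next we show that $T$ is itself self-similar. Let $\cQ$ be the set of half-cubes that are contained both in $[0,\ell/2]^d$ and in $\ell F_1$.

\begin{lemma}\label{tile}
The set $\cQ$ has $m$ elements, and $\ell T=\bigcup_{Q\in\cQ}\iota_Q(T)$. Let $f\in C(T)$ and put $u=f(\cdot/\ell)\in C(\ell T)$. Then $f\in\cT$ if and only if $u\circ\iota_Q\in\cT$ for all $Q\in\cQ$. In this case
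$$
q_{\tau\lambda}[f]=\rho\sum_{Q\in\cQ}q_\lambda[u\circ\iota_Q]\,.
$$
\end{lemma}

\begin{proof}
The reflections $x_i\mapsto\ell-x_i$ generate a group of order $2^d$. It acts freely on the $2^dm$ half-cubes in $\ell F_1$, and $\cQ$ contains exactly one member of each orbit. Thus $\cQ$ has $m$ elements. Each element $g$ of the group satisfies $\pi\circ g=\pi$, and hence $\iota_{gQ}=g\circ\iota_Q$.

Any $x\in\ell T$ lies in $\iota_Q(T)$ for some $Q\subset\ell F_1$. The element $g$ with $gQ\in\cQ$ reflects only coordinates for which $x_i=\ell/2$, so $x=gx\in\iota_{gQ}(T)$. This gives the formula for $\ell T$, the other inclusion being clear.

Let $U(x)=f(\pi(x/\ell))$ for $x\in\ell F$. By (E2) and Lemma~\ref{fold}, $f\in\cT$ if and only if $U\circ\iota_Q\in\cT$ for all $Q\subset\ell F_1$. By \eqref{eq:scaling} we then have
$$
2^dq_{\tau\lambda}[f]=\rho\sum_{Q\subset\ell F_1}q_\lambda[U\circ\iota_Q]\,.
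$$
The function $U$ is invariant under the group and equals $u$ on $\ell T$. Therefore each $u\circ\iota_Q$ with $Q\in\cQ$ accounts for $2^d$ terms of the sum.
\end{proof}

\subsection{Three boundary conditions}

Let $\cT^\rN=\cT$ and
\begin{align*}
\cT^\rM&=\{f\in\cT: f(x)=0\text{ whenever some }x_i=\tfrac12\}\,,\\
\cT^\rD&=\{f\in\cT: f(x)=0\text{ whenever some }x_i\in\{0,\tfrac12\}\}\,.
\end{align*}
For $\#\in\{\rD,\rM,\rN\}$ put $n^\#(\lambda)=\ind(q_\lambda;\cT^\#)$. By definition,
\begin{equation}\label{eq:order}
n^\rD(\lambda)\leq n^\rM(\lambda)\leq n^\rN(\lambda)\leq N^\rN(\lambda)<\infty\,.
\end{equation}
Thus $n^\rN-n^\rD$ is the sum of the nonnegative functions $n^\rN-n^\rM$ and $n^\rM-n^\rD$. The heart of the proof is that each of them improves one of the bracketing inequalities.

\begin{proposition}\label{key}
For all $\lambda>0$,
\begin{equation}\label{eq:cell}
2^dn^\rD(\lambda)\leq N^\rD(\lambda)\leq N^\rN(\lambda)\leq(2^d-1)\,n^\rN(\lambda)+n^\rM(\lambda)\,.
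\end{equation}
Moreover,
\begin{align}
n^\rN(\tau\lambda)&\leq m\,n^\rN(\lambda)-\bigl(n^\rN(\lambda)-n^\rM(\lambda)\bigr)\,,\label{eq:upper}\\
n^\rD(\tau\lambda)&\geq m\,n^\rD(\lambda)+\bigl(n^\rM(\lambda)-n^\rD(\lambda)\bigr)\,.\label{eq:lower}
\end{align}
\end{proposition}

We postpone the proof and first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\kappa=n^\rN-n^\rD$. When we subtract \eqref{eq:lower} from \eqref{eq:upper}, the function $n^\rM$ cancels and we obtain
$$
\kappa(\tau\lambda)\leq(m-1)\,\kappa(\lambda)\qquad\text{for all }\lambda>0\,.
$$
If $0<\lambda\leq\lambda_2^\rN$, then $\kappa(\lambda)\leq N^\rN(\lambda)=1$. Hence $\kappa(\lambda)\leq(m-1)^n$ for $0<\lambda\leq\tau^n\lambda_2^\rN$. By \eqref{eq:order} and \eqref{eq:cell} we have $N^\rN-N^\rD\leq2^d\kappa$. This proves the last inequality in \eqref{eq:explicit}. Since $\tau^\beta=m-1$, it follows that
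\begin{equation}\label{eq:diff}
0\leq N^\rN(\lambda)-N^\rD(\lambda)\leq C(1+\lambda^\beta)\qquad\text{for all }\lambda>0\,.
\end{equation}

By \eqref{eq:bracket}, the sequence $m^{-j}N^\rD(\tau^j\lambda)$ is nondecreasing in $j$ and the sequence $m^{-j}N^\rN(\tau^j\lambda)$ is nonincreasing. By \eqref{eq:diff} they have a common limit $\nu(\lambda)$, and for $j\geq0$ and $\#\in\{\rD,\rN\}$,
\begin{equation}\label{eq:uniform}
\bigl|m^{-j}N^\#(\tau^j\lambda)-\nu(\lambda)\bigr|\leq C(1-1/m)^j(1+\lambda^\beta)\,.
\end{equation}
The convergence is locally uniform, so $\nu$ is nondecreasing and left-continuous. By construction, $\nu(\tau\lambda)=m\nu(\lambda)$ and $N^\rD\leq\nu\leq N^\rN$.

Therefore $G(s)=e^{-\alpha s}\nu(e^s)$ has period $\ln\tau$ and satisfies \eqref{eq:explicit}. Choose $\lambda_0$ with $N^\rD(\lambda_0)\geq1$. On $[\lambda_0,\tau\lambda_0]$ we have $1\leq\nu\leq m\nu(\lambda_0)$, so $G$ is bounded above and away from zero. Finally, \eqref{eq:weyl} is \eqref{eq:uniform} with $j=0$.
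\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
\emph{Step 1. Proof of \eqref{eq:cell}.} Given $h_Q\in\cT^\rD$ for each half-cube $Q\subset[0,1]^d$, let $u=\sum_Q\mathbf 1_Q\,h_Q\circ\pi$ on $F$. Since $h_Q\circ\pi$ vanishes on $\partial Q$, the function $u$ is continuous, vanishes on $\partial F$, and satisfies $u\circ\iota_Q=h_Q$. By Lemma~\ref{fold}, $u\in\cC_0$ and $\cE_\lambda[u]=\sum_Qq_\lambda[h_Q]$. This gives the first inequality. The second is clear.

For the third, decompose $\cC$ into $2^d$ subspaces according to parity under the reflections $x_i\mapsto1-x_i$. By (E1) they are $\cE_\lambda$-orthogonal. If $u$ lies in one of them, then $u\circ\iota_Q=\pm u|_T$ for all $Q\subset[0,1]^d$, so $\cE_\lambda[u]=2^dq_\lambda[u|_T]$ by Lemma~\ref{fold}. Each subspace therefore contributes at most $n^\rN(\lambda)$ to the index. If $u$ is odd under all $d$ reflections, then $u|_T\in\cT^\rM$, so this subspace contributes at most $n^\rM(\lambda)$.

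\emph{Step 2. Proof of \eqref{eq:upper}.} Since $0\in F_1$ we have $0\in S$. Hence the $2^d$ half-cubes in $[0,1]^d$ belong to $\cQ$, and $F\subset\ell T$. We keep this copy of $F$ in one piece and cut apart the rest. For $f\in\cT$ and $u=f(\cdot/\ell)$, Lemmas~\ref{fold} and~\ref{tile} give $u|_F\in\cC$ and
$$
\rho^{-1}q_{\tau\lambda}[f]=\cE_\lambda[u|_F]+\sum_{Q\in\cQ,\ Q\not\subset[0,1]^d}q_\lambda[u\circ\iota_Q]\,.
$$
Consequently, using \eqref{eq:cell},
$$
n^\rN(\tau\lambda)\leq N^\rN(\lambda)+(m-2^d)\,n^\rN(\lambda)\leq(m-1)\,n^\rN(\lambda)+n^\rM(\lambda)\,.
$$

\emph{Step 3. Proof of \eqref{eq:lower}.} This time we group the half-cubes around the vertex $(1,\dots,1)$. Let $B=[\frac12,\frac32]^d$ and $\cQ_*=\{Q\in\cQ: Q\subset B\}$. Then $B\subset[0,\ell/2]^d$ because $\ell\geq3$. The number $m_*$ of elements of $\cQ_*$ is positive because $[\frac12,1]^d\in\cQ_*$.

Let $g\in\cT^\rM$, and let $h_Q\in\cT^\rD$, $Q\in\cQ$, satisfy
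\begin{equation}\label{eq:constraint}
\sum_{Q\in\cQ_*}h_Q=0\,.
\end{equation}
On $\ell T$ define
$$
u=\mathbf 1_B\,g\circ\pi+\sum_{Q\in\cQ}\mathbf 1_Q\,h_Q\circ\pi\,.
$$
For $x\in\partial B$ some coordinate of $\pi(x)$ equals $\frac12$, so $g\circ\pi$ vanishes on $\partial B$. Likewise $h_Q\circ\pi$ vanishes on $\partial Q$. It follows that $u$ is continuous and vanishes on the boundary of $[0,\ell/2]^d$. We have $u\circ\iota_Q=g+h_Q$ for $Q\in\cQ_*$, and $u\circ\iota_Q=h_Q$ for the other $Q\in\cQ$. By Lemma~\ref{tile}, the function $f=u(\ell\,\cdot)$ lies in $\cT^\rD$ and
$$
\rho^{-1}q_{\tau\lambda}[f]=m_*\,q_\lambda[g]+\sum_{Q\in\cQ}q_\lambda[h_Q]\,,
$$
where the cross terms have cancelled by \eqref{eq:constraint}.

The families $(h_Q)$ satisfying \eqref{eq:constraint} form the space $\cT^\rD\otimes W$, where $W$ is a hyperplane in $\R^{\cQ}$. A choice of an orthonormal basis of $W$ identifies the form $\sum_Qq_\lambda[h_Q]$ on this space with the orthogonal sum of $m-1$ copies of $q_\lambda$ on $\cT^\rD$. We conclude that
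$$
n^\rD(\tau\lambda)\geq n^\rM(\lambda)+(m-1)\,n^\rD(\lambda)\,,
$$
which is \eqref{eq:lower}.
\end{proof}

\section{The local Weyl law}

We now prove Theorem~\ref{density}. Fix $\#\in\{\rD,\rN\}$ and write
$$
e(\lambda,x)=\sum_{\lambda_n^\#<\lambda}\varphi_n(x)^2\,,\qquad Z^\#(t)=\Tr e^{-tH^\#}\,.
$$
We use the domain monotonicity of heat kernels of regular Dirichlet forms: imposing a Dirichlet condition outside an open set decreases the kernel, and it decreases further when the open set shrinks; see \cite[Chapter 4]{FOT}. In particular, the kernel $p_t^\#$ of $e^{-tH^\#}$ satisfies $0\leq p_t^\#\leq p_t$ almost everywhere.

\begin{proof}[Proof of Theorem~\ref{density}]
For almost every $x$,
$$
\sum_ne^{-t\lambda_n^\#}\varphi_n(x)^2=\int_Fp_{t/2}^\#(x,y)^2\,d\mu(y)\leq p_t(x,x)\,.
$$
With $t=1/\lambda$ and (E3) this gives $e(\lambda,x)\leq C\lambda^\alpha$ for $\lambda\geq1$. By approximation in $L^1$, it therefore suffices to treat $V=\mathbf 1_A$ for a cell $A=\Psi(F)$, where $\Psi=\Psi_{a_1}\circ\dots\circ\Psi_{a_k}$. Note that $\mu(A)=m^{-k}$. Put
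$$
f_j(\lambda)=m^{-j}\int_Ae(\tau^j\lambda,x)\,d\mu(x)\,,\qquad g_j(\lambda)=m^{-j}N^\#(\tau^j\lambda)\,.
$$
We have to show that $f_j\to\mu(A)\nu$ uniformly on $[1,\tau]$.

\emph{Step 1. Laplace transforms.} Let $z(t)=\int_0^\infty e^{-t\lambda}\,d\nu(\lambda)$, so that $z(\tau t)=z(t)/m$. By \eqref{eq:uniform}, $m^{-j}Z^\#(\tau^{-j}t)\to z(t)$ for both boundary conditions. Define
$$
Z_A(t)=\int_A\int_Fp_{t/2}^\#(x,y)^2\,d\mu(y)\,d\mu(x)\,.
$$
By (E2), the Laplacian with a Dirichlet condition outside the open set $\Psi(F\setminus\partial F)\subset F\setminus\partial F$ is unitarily equivalent to $\tau^kH^\rD$. Domain monotonicity gives $Z_A(t)\geq Z^\rD(\tau^kt)$, and so
$$
\liminf_{j\to\infty}m^{-j}Z_A(\tau^{-j}t)\geq m^{-k}z(t)\,.
$$
The sum of $Z_A$ over the $m^k$ cells of level $k$ is $Z^\#$. Hence, for each cell, the limit exists and equals $m^{-k}z(t)$. In other words,
$$
\int e^{-t\lambda}\,df_j(\lambda)\to\mu(A)\,z(t)\qquad\text{for all }t>0\,.
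$$
By the continuity theorem for Laplace transforms \cite[Section XIII.1]{Fe}, $f_j(\lambda)\to\mu(A)\nu(\lambda)$ at every continuity point $\lambda>0$ of $\nu$.

\emph{Step 2. Uniformity.} Both $f_j$ and the difference $g_j-f_j$ are nondecreasing. Therefore
\begin{equation}\label{eq:increments}
|f_j(s)-f_j(s')|\leq|g_j(s)-g_j(s')|\qquad\text{for all }s,s'>0\,.
\end{equation}
By compactness it is enough to prove that $f_j(s_j)-\mu(A)\nu(s_j)\to0$ along any subsequence on which $s_j\to s\in[1,\tau]$ and either $s_j\leq s$ for all $j$ or $s_j>s$ for all $j$. Choose a continuity point $s'$ of $\nu$, with $s'<s$ in the first case and $s'>s$ in the second. By Step~1, \eqref{eq:increments} and \eqref{eq:uniform},
$$
\limsup_{j\to\infty}|f_j(s_j)-\mu(A)\nu(s_j)|\leq2\limsup_{j\to\infty}|\nu(s_j)-\nu(s')|\,.
$$
The right side tends to zero as $s'\to s$. In the first case this follows from the left-continuity of $\nu$, and in the second from the existence of $\nu(s+)$.
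\end{proof}

\section{The periodic coefficient}

\subsection{Jumps and localized eigenfunctions}

The first inequality in \eqref{eq:filonov} below comes from a dimension count of the kind used by Filonov \cite{Fi} to compare Dirichlet and Neumann eigenvalues.

\begin{proof}[Proof of Corollary~\ref{jumps}]
We claim that, for $\lambda>0$ and $\#\in\{\rD,\rN\}$,
\begin{equation}\label{eq:filonov}
N^\rD(\lambda+)-N^\rN(\lambda)\leq\dim\cL(\lambda)\leq N^\#(\lambda+)-N^\#(\lambda)\,.
\end{equation}
The second inequality is obvious. For the first, consider the linear combinations $u$ of Dirichlet eigenfunctions with eigenvalues $\leq\lambda$ that are orthogonal to all Neumann eigenfunctions with eigenvalues $<\lambda$. They form a space of dimension at least $N^\rD(\lambda+)-N^\rN(\lambda)$. Expanding such a $u$ in Dirichlet eigenfunctions gives $\cE_\lambda[u]\leq0$, while expanding it in Neumann eigenfunctions gives $\cE_\lambda[u]\geq0$. Thus $\cE_\lambda[u]=0$, and both expansions involve only the eigenvalue $\lambda$. This means that $u\in\cL(\lambda)$.

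Let $J(\lambda)=\nu(\lambda+)-\nu(\lambda)$. By Theorem~\ref{main}, the two outer expressions in \eqref{eq:filonov} equal $J(\lambda)+O(\lambda^\beta)$ for $\lambda\geq1$. This proves the assertion about multiplicities. It also shows that
$$
J(\lambda)=m^{-n}J(\tau^n\lambda)=m^{-n}\dim\cL(\tau^n\lambda)+O\bigl((1-1/m)^n\bigr)
$$
for fixed $\lambda>0$ as $n\to\infty$. In particular, $G$ is continuous if all the spaces $\cL(\lambda)$ are trivial.

For the converse, given $a\in S$ and $u\in\cC_0$, let $E_au\in\cC_0$ equal $u\circ\Psi_a^{-1}$ on $\Psi_a(F)$ and zero elsewhere. By (E2), $E_a$ extends to a bounded map on the form domain of $H^\rD$. By polarization of \eqref{eq:scaling},
$$
\cE_{\tau\lambda}(E_au,\phi)=\rho\,\cE_\lambda(u,\phi\circ\Psi_a)\qquad\text{for all }\phi\in\cC\,.
$$
Hence $E_a$ maps $\cL(\lambda)$ injectively into $\cL(\tau\lambda)$. The ranges for different $a$ are orthogonal, so $\dim\cL(\tau\lambda)\geq m\dim\cL(\lambda)$. It follows that $J(\lambda)\geq\dim\cL(\lambda)$, which completes the proof.
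\end{proof}

\subsection{Carpets with spectral gaps}

Our examples consist of a heavy central block that is joined to a thin frame by four thin bridges. Let $d=2$, let $k\geq3$ be odd, and put $\ell=3k$ and
$$
S=\{k,\dots,2k-1\}^2\cup\bigl\{a\in\{0,\dots,\ell-1\}^2: a_1\text{ or }a_2\text{ lies in }\{0,\tfrac{\ell-1}2,\ell-1\}\bigr\}\,.
$$
The set $F_1$ is symmetric, has connected interior, and contains the sides of the unit square. No $2\times2$ square of indices meets $S$ in exactly one of its diagonals. Indeed, both indices on this diagonal would have to lie in the central block, and then so would the other two. Thus $F$ is a generalized Sierpi\'nski carpet.

\begin{proposition}\label{ratio}
There is an absolute constant $c>0$ such that $\lambda_2^\rN\geq ck\,\lambda_1^\rD>0$ for all sufficiently large odd $k$.
\end{proposition}

Theorem~\ref{gaps} follows quickly from this bound.

\begin{proof}[Proof of Theorem~\ref{gaps}]
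Take $k$ so large that Proposition~\ref{ratio} applies and $ck\geq K$. For $\lambda_1^\rD<\lambda\leq\lambda_2^\rN$ we have $N^\rD(\lambda)=N^\rN(\lambda)=1$. By \eqref{eq:bracket}, $N^\#(\tau^n\lambda)=m^n$ for these $\lambda$ and all $n\geq0$. Hence $\lambda^\#_{m^n}\leq\tau^n\lambda_1^\rD$ and $\lambda^\#_{m^n+1}\geq\tau^n\lambda_2^\rN$. Moreover, $G(\ln\lambda)=\lambda^{-\alpha}$ on the same interval, so $G$ is not constant.
\end{proof}

The proof of Proposition~\ref{ratio} combines a comparison of means on neighbouring cells, as in \cite{KZ}, with the shorting bound for $\rho$ from \cite{BB99}. We give the details because the constants must not depend on $k$.

\begin{proof}[Proof of Proposition~\ref{ratio}]
If $\lambda_1^\rD$ were zero, \eqref{eq:bracket} would give $N^\rD(1)\geq m^nN^\rD(\tau^{-n})\geq m^n$ for all $n$, which is impossible. Thus $\Lambda:=\min\{\lambda_1^\rD,\lambda_2^\rN\}>0$. We write $\bar u=\int u\,d\mu$.

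\emph{Step 1.} If $u\in\cC$ vanishes on one side of the unit square, then
\begin{equation}\label{eq:mean}
\bar u^2\leq16\Lambda^{-1}\cE[u]\,.
\end{equation}
To see this, let $v=\min_g|u\circ g|$, where $g$ runs through the four rotations of the square. Then $v\in\cC_0$. Dirichlet forms satisfy $\cE[\min\{v_1,v_2\}]\leq\cE[v_1]+\cE[v_2]$, so $\cE[v]\leq4\cE[u]$ and $\|v\|^2\leq4\cE[u]/\lambda_1^\rD$. On the other hand,
$$
\bigl\|v-|\bar u|\bigr\|^2\leq\sum_g\|u\circ g-\bar u\|^2\leq4\cE[u]/\lambda_2^\rN\,.
$$
The triangle inequality gives \eqref{eq:mean}.

\emph{Step 2.} We show that
\begin{equation}\label{eq:tau}
\tau\geq k^2(k-1)/3\,.
\end{equation}
Call $h\in\cC$ admissible if $h=0$ on $\{x_1=0\}$ and $h=1$ on $\{x_1=1\}$. Such functions exist by regularity. The infimum $I$ of their energies is positive, by \eqref{eq:mean} applied to $h$ and to $1-h$. By (E1), averaging over the reflection $x_2\mapsto1-x_2$ does not increase the energy, so we may restrict attention to admissible $h$ that are even under this reflection.

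Let $t_0=0$ and $t_j=\min\{1,(j-1)/(k-1)\}$ for $1\leq j\leq\ell$. Define $\tilde h$ by
$$
\tilde h\circ\Psi_a=t_{a_1}+(t_{a_1+1}-t_{a_1})\,h\,,\qquad a\in S\,.
$$
These definitions agree where cells meet, so $\tilde h$ is admissible by (E2). The increment $t_{j+1}-t_j$ equals $1/(k-1)$ for $1\leq j\leq k-1$ and vanishes otherwise. Each of these $k-1$ columns contains three elements of $S$. Therefore
$$
I\leq\cE[\tilde h]=\frac{3\rho}{k-1}\,\cE[h]\,.
$$
Taking the infimum over $h$ gives $\rho\geq(k-1)/3$. Since $m\geq k^2$, we obtain \eqref{eq:tau}.

\emph{Step 3.} We show that
\begin{equation}\label{eq:poincare}
\lambda_2^\rN\geq\frac{\tau\Lambda}{1+1664\,\ell^2}\,.
\end{equation}
Let $u\in\cC$ and $u_a=u\circ\Psi_a$. Regard $S$ as a graph in which $a\sim b$ if $|a-b|=1$. If $a\sim b$, then for a suitable reflection $R$ of the square the function $u_a-u_b\circ R$ vanishes on one side. By \eqref{eq:mean},
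$$
|\bar u_a-\bar u_b|^2\leq32\Lambda^{-1}\bigl(\cE[u_a]+\cE[u_b]\bigr)\,.
$$
Every vertex has at most four neighbours. Summing over the edges and using (E2), we find
$$
D:=\sum_{\{a,b\}:\,a\sim b}|\bar u_a-\bar u_b|^2\leq\frac{128}{\rho\Lambda}\,\cE[u]\,.
$$

Let $y$ be the mean of the numbers $\bar u_a$ over the central block. The $k\times k$ grid graph has spectral gap $4\sin^2(\pi/(2k))\geq4/k^2$, so the block contributes at most $k^2D/4$ to $\sum_a|\bar u_a-y|^2$. There are at most $6\ell$ other vertices. The graph $S$ has diameter at most $2\ell$, so by the Cauchy--Schwarz inequality each of them satisfies $|\bar u_a-y|^2\leq2\ell D$. Altogether, $\sum_a|\bar u_a-y|^2\leq13\ell^2D$. Consequently,
$$
\|u-\bar u\|^2\leq\|u-y\|^2=\frac1m\sum_{a\in S}\bigl(\|u_a-\bar u_a\|^2+|\bar u_a-y|^2\bigr)\leq\frac{1+1664\,\ell^2}{\tau\Lambda}\,\cE[u]\,.
$$
This proves \eqref{eq:poincare}.

By \eqref{eq:tau} and \eqref{eq:poincare}, $\lambda_2^\rN\geq ck\Lambda$ with an absolute constant $c>0$. As soon as $ck>1$, this forces $\Lambda=\lambda_1^\rD$, and the proposition follows.
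\end{proof}

\end{document}
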